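\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\bC}{\mathbb C}\newcommand{\bP}{\mathbb P}\newcommand{\bZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}\newcommand{\cS}{\mathcal S}\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}\newcommand{\cP}{\mathcal P}\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
\newcommand{\fh}{\mathfrak h}\newcommand{\fp}{\mathfrak p}
\newcommand{\ii}{\mathrm i}\newcommand{\vs}{\varsigma}
\newcommand{\sfb}{\mathsf b}\newcommand{\sw}{\mathsf w}
\newcommand{\bl}{{\boldsymbol\lambda}}\newcommand{\cl}{\mathrm{cl}}
\DeclareMathOperator*{\Res}{Res}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
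\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Remodeling for elliptic Calabi--Yau 3-folds of conic type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14N35, Secondary 14J33}

\begin{abstract}
We prove an all genus remodeling theorem for a class of elliptically fibered Calabi--Yau 3-folds, without assuming a torus action. The 3-folds are those which degenerate to two blown-up conic bundles meeting along an ADE surface. Their Gromov--Witten invariants in charged curve classes are computed by logarithmic topological recursion on a Weyl group cover of an elliptic curve modulo $\pm1$. There are infinitely many examples of each of the types $A_r$, $D_r$, $E_6$, $E_7$. The simplest one gives all genus mirror symmetry for the local rational elliptic surface, that is, for the E-string, with all ten K\"ahler parameters.
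\end{abstract}

\maketitle

{\small\tableofcontents}

\section{Introduction}

\subsection{Background and motivation}

\subsubsection{Remodeling in the presence of a torus}
Bouchard, Klemm, Mari\~no and Pasquetti \cite{BKMP} conjectured that the Eynard--Orantin recursion \cite{EO07} on the mirror curve of a toric Calabi--Yau 3-fold computes its Gromov--Witten (GW) invariants in every genus. Eynard--Orantin \cite{EO15} proved this in the smooth case, and Fang--Liu--Zong \cite{FLZ} proved it for semi-projective orbifolds. The theorem has since been extended to several branes, and it has been used to prove the crepant transformation conjecture and the holomorphic anomaly equations for these targets \cite{FLYZ1,FLYZ2}. Fang--Lan--Ma and Fang--Lan \cite{FLM,FL} treat two non-toric families, the binary dihedral orbifolds $[\bC^2/\Gamma]\times\bC$ and their resolutions.

These proofs work with equivariant GW theory for a torus preserving the volume form. The recursion needs only a curve, so one expects remodeling to hold when no such torus exists. The difficulty is on the A-model side, where localization and the semisimple Frobenius structure are both lost.

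\subsubsection{Elliptic Calabi--Yau 3-folds}
Elliptic fibrations are a natural test. The basic example is the canonical bundle of a rational elliptic surface, also called local $\frac12$K3, whose topological string is the E-string \cite{MNVW}. Physicists have found its mirror curve \cite{ES,CHKSW}, and curves of higher genus for related six-dimensional theories \cite{HKYY,CLW}. Sakai \cite{Sa} computed the B-model up to genus three from the holomorphic anomaly equation and the gap condition. Several vertex formulas have been proposed on the basis of brane constructions \cite{KTY,KY}. To my knowledge, it has not been proved that topological recursion on these curves computes GW invariants.

\subsection{Statement of the main result and outline of the proof}
Let $G(u_1,u_2)$ be a simple plane curve singularity. The ADE surface $\xi^2=G$ is a bisection of $\bP^1\times\bC^2\to\bC^2$; let $Z$ be its minimal resolution. We say that a Calabi--Yau 3-fold $Y$ is \emph{of conic type} if it degenerates to a union $W_-\cup_ZW_+$, where $W_\pm$ are obtained from $\bP^1\times\bC^2$ by blowing up curves in the bisection (Definition \ref{def:conic}). Such a 3-fold is fibered in genus one curves over a neighborhood of $0\in\bC^2$, and its fiber over $0$ contains surfaces. The simplest examples $Y_\kappa$, $\kappa\ge2$, are crepant resolutions of
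\begin{equation}\label{eq:Ykappa}
\eta\,(\eta-\xi^2+u_1u_2)=s\prod_{j=1}^{\kappa+2}(u_1-c_ju_2).
\end{equation}

Each blown-up curve $b$ has a K\"ahler parameter $x_b$, and the elliptic fiber has a parameter $p$. If the same compact curve is blown up at two steps $k$ and $l$, there is a vector field $\partial_{kl}=\partial/\partial x_k-\partial/\partial x_l$. These vector fields span the Coulomb directions. A curve class is \emph{charged} if its K\"ahler monomial is not annihilated by all of them. Let $F_g^Y$ be the genus $g$ GW potential of the charged classes.

The mirror curve is a Weyl group cover of $E/\pm1$, where $E=\bC^*/p^{\bZ}$. For $Y_\kappa$ it is the hyperelliptic curve of genus $\kappa-1$ given, modulo $x\mapsto-x$, by
\begin{equation}\label{eq:vD}
\mathsf y+\mathsf y^{-1}\prod_{f=1}^{2\kappa+4}\vartheta(m_f-x)\,\vartheta(m_f+x)=P(x).
\end{equation}
Here $\vartheta$ is the odd Jacobi theta function and $P$ is an even theta function. Let $\omega_{g,n}$ be the invariants of the logarithmic topological recursion on the mirror curve. Each $\partial_{kl}$ has a dual cycle $B_{kl}$.

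\medskip\noindent
\textbf{Theorem \ref{thm:main} (remodeling for 3-folds of conic type).}
\emph{Let $Y$ be of conic type. The series $\partial_{kl}F_g^Y$ converge in a large radius region which does not depend on $g$. Under the mirror map,
\[
(-1)^{g-1}\,\partial_{kl}F^Y_g=\oint_{B_{kl}}\omega_{g,1}\qquad(g\ge2).
\]
For $g=0,1$ this holds up to a polynomial of degree at most $2-2g$ in the $x_b$ and $\log p$.}

\medskip\noindent
\textbf{Corollary \ref{cor:E} (the E-string).}
\emph{The recursion on the genus one curve \eqref{eq:vD} with $\kappa=2$ computes the local GW invariants $N_{g,\beta}$ of a rational elliptic surface $S$, for all $g$ and all $\beta$ with $K_S\cdot\beta\ne0$.}

\medskip
The proof has three steps.

First we degenerate $Y$ to a chain of conic bundles. The inner members of the chain fiber over the symplectic surface $Z$, and a cosection reduces their relative invariants to a toric calculation. The two end members can be deformed until the bisection contains no compact curve. A dimension count then shows that their connected relative invariants have at most two contact points. It follows that the GW partition function of $Y$ is a sum over tuples of partitions with a quadratic interaction (Theorem \ref{thm:A}).

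Next we show that the correlators of this sum satisfy an exponential loop equation. The $\omega_{g,n}$ satisfy the same equation, and its solution is unique (Theorem \ref{thm:corr}).

Finally, a contour integral converts $\partial_{kl}$ of the partition sum into a $B$-period.

\subsection{Some remarks}
\begin{itemize}
\item The theorem determines all charged invariants. It says nothing about uncharged classes, whose moduli spaces need not be compact. The B-model free energies are accordingly defined by their special geometry relations.
\item All the $\omega_{g,n}$ are identified with A-model correlators. I do not identify these correlators with counts of bordered curves.
\item In type $A$ the recursion is the usual one on a branched cover of $\bP^1$, with a logarithmic term as in \cite{ABDKS2}. In types $D$ and $E$ it takes values in the reflection representation. Equivariant recursions in type $D$ also appear in \cite{FLM,FL}.
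\item Several ideas come from earlier work. Deforming an ADE surface to remove its curves is standard; see \cite{Ma}. The end members of the chain play the role of the O7$^-$-planes of the physics literature; see \cite{HZ}. The description of the mirror curve follows the limit shape method of \cite{NO,NP}. The loop equation for partitions is Nekrasov's \cite{Ne}, and its use for asymptotic expansions follows \cite{BGG,BEO}.
\end{itemize}

\subsection{Future work}
Degenerations of K3 surfaces lead to similar chains, in which $Z$ is an elliptic surface. The elliptic fiber cannot be deformed away in the end members, so Lemma \ref{lem:cap} acquires corrections. I do not treat this case or compact Calabi--Yau 3-folds.

\subsection{Overview of the paper}
Section \ref{sec:geom} defines the 3-folds and gives examples. Section \ref{sec:A} computes their GW invariants. Sections \ref{sec:curve} and \ref{sec:B} construct the mirror curve and the B-model. Section \ref{sec:proof} proves the main theorem.

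Throughout, $\ii=\sqrt{-1}$ and
\[
\vs(x)=e^{x/2}-e^{-x/2},\qquad \cS=\frac{\vs(\hbar\partial_x)}{\hbar\partial_x}.
\]
A box $\square$ of a partition $\lambda$ has content $c(\square)$ and hook length $h(\square)$. We put
\begin{equation}\label{eq:e}
e_\lambda(x)=\sum_{j\ge1}e^{x(\lambda_j-j+1/2)}=\frac1{\vs(x)}+\vs(x)\sum_{\square\in\lambda}e^{xc(\square)}.
\end{equation}

\section{A-model Geometry and Topology}\label{sec:geom}

Let $U$ be a small ball around $0\in\bC^2$. Our spaces are projective over an \'etale neighborhood of $0$ and are restricted to $U$. Homology refers to the restricted spaces, and we shrink $U$ when convenient.

\subsection{Blocks}
Let $\bar W=\bP^1\times U$ and $\bar Z=\{\xi^2=G\}$, an anticanonical divisor of $\bar W$. Let $Z\to\bar Z$ be the minimal resolution. It is holomorphic symplectic and has cohomology only in degrees $0$ and $2$. Put
\[
\fh=H_2(Z;\bC),\qquad(\alpha,\alpha')=-\alpha\cdot\alpha'.
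\]
The exceptional curves are the simple roots of an ADE root system in $\fh$.

\begin{definition}
A \emph{block} is an iterated blow-up $W\to\bar W$ along smooth connected curves lying in the successive strict transforms of $\bar Z$, performed in two stages. First, non-compact curves are blown up until the strict transform is smooth; the result $W^0$ is the \emph{cap} of $W$. After that, any finite sequence of compact or non-compact curves is blown up.
\end{definition}

The strict transforms of $\bar Z$ are anticanonical and crepant over $\bar Z$. From the cap onward they are therefore equal to $Z$.

Let $W_-$ and $W_+$ be blocks. We order their centers $b$ by listing those of $W_-$ in the order of blowing up, followed by those of $W_+$ in the reverse order. We write $b\in\pm$ to indicate the block. The letters $j,k,l$ will denote compact centers, and $f$ will denote a non-compact one.

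Let $E_b$ be the total transform of the exceptional divisor of $b$. Put $\Gamma_b=E_b|_Z$, and define $\gamma_b\in\fh$ by $(\gamma_b,\alpha)=\Gamma_b\cdot\alpha$. A compact center $k$ is a simple root $\alpha_k$, and $\gamma_k=-\alpha_k$. If $W_-\cup_ZW_+$ has a semistable smoothing, the two normal bundles of $Z$ are dual, so
\begin{equation}\label{eq:ss}
\sum_b\gamma_b=0.
\end{equation}

\subsection{K\"ahler parameters}
The parameters are $p$ and $X_b=e^{x_b}$, subject to
\begin{equation}\label{eq:rel}
\sum_bx_b\gamma_b=0.
\end{equation}
For classes $\beta_\pm\in H_2(W_\pm)$ with $Z\cdot\beta_-=Z\cdot\beta_+$, set
\[
Q^\beta=p^{\deg\beta_+}\prod_{b\in-}X_b^{E_b\cdot\beta_-}\prod_{b\in+}X_b^{-E_b\cdot\beta_+},
\]
where $\deg$ is the degree over $\bP^1$. By \eqref{eq:rel}, $Q^\beta$ depends only on $\beta=\beta_-+\beta_+\in H_2(W_-\cup W_+)$. It determines $\beta$ modulo torsion. For each compact center put
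\begin{equation}\label{eq:Qk}
d_k=-\sum_{b<k}(\gamma_b,\alpha_k),\qquad Q_k=\prod_{b<k}(X_b/X_k)^{(\gamma_b,\alpha_k)}.
\end{equation}
The \emph{large radius region} $\cU_\delta$ is the set on which the monomials
\begin{equation}\label{eq:small}
X_b/X_a\ \ (a<b),\qquad X_aX_b,\qquad p/(X_aX_b),\qquad Q_k
\end{equation}
all have modulus less than $\delta$. Our generating series are power series in these monomials.

\begin{definition}\label{def:conic}
A Calabi--Yau 3-fold $Y$ is \emph{of conic type} if it is a fiber $\cY_s$, $s\ne0$ small, of a smooth 4-fold $\cY$ projective over $U\times\Delta$, where $\Delta$ is a disk, such that:
\begin{enumerate}
\item $\cY_0=W_-\cup_ZW_+$ is a reduced normal crossing union of two blocks, glued by the identity of $Z$;
\item $\cU_1$ is non-empty.
\end{enumerate}
\end{definition}

By scaling logarithms, (2) implies that every $\cU_\delta$ is non-empty. Since $H_1(Z)=0$, there are no vanishing 2-cycles, so $H_2(Y)\to H_2(\cY_0)$ is injective. Thus no K\"ahler parameter of $Y$ is lost in the degeneration.

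If $\alpha_k=\alpha_l$, then $\partial_{kl}=\partial/\partial x_k-\partial/\partial x_l$ is tangent to \eqref{eq:rel}. A class $\beta$ is \emph{charged} if $\partial_{kl}Q^\beta\ne0$ for some such pair. In that case $E_k\cdot\beta_\pm\neq0$ for some compact center $k$.

The divisors $E_k$ lie over $0\in U$, so curves in the other fibers of $\cY_0\to U$ are uncharged. By specialization, the same is true for curves of $Y$ lying over a collar of $\partial U$. Hence the moduli spaces of connected stable maps to $\cY$ in a charged class are proper over $\Delta$. We define
\[
F_g^Y=\sum_{\beta\ \mathrm{charged}}N_{g,\beta}\,Q^\beta,\qquad N_{g,\beta}=\deg[\overline{\mathcal M}_g(Y,\beta)]^{\mathrm{vir}}.
\]

\subsection{Examples}
We use the following construction. Let $Z=\{q=0\}$ be a smooth anticanonical divisor in a smooth 3-fold $W$. Let $\mathsf f_1\cdots \mathsf f_m$ be a section of $\cO(2Z)$, each of whose factors cuts a smooth curve on $Z$. In $\mathrm{Tot}\,\cO(Z)\times\Delta$ consider the family of Calabi--Yau double covers
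\begin{equation}\label{eq:smoothing}
\eta\eta'=s\,\mathsf f_1\cdots \mathsf f_m,\qquad\eta'=\eta-q.
\end{equation}
Blowing up the Weil divisor $(\eta,\mathsf f_i)$ or $(\eta',\mathsf f_i)$ is a small modification which removes $\mathsf f_i$ from the equation. On the central fiber it blows up one of the two components along $Z\cap\{\mathsf f_i=0\}$. After $m$ steps we have a semistable degeneration.

To verify condition (2), take $|p|=e^{-4}$ and $|X_b|=e^{-1\mp\tau_b}$ for $b\in\pm$. Choose the $\tau_b>0$ small and, within each block, rapidly decreasing in the order of blowing up. In each block, the first center $b$ with $(\gamma_b,\alpha_k)\ne0$ is the one which creates the curve $\alpha_k$, and for it $(\gamma_b,\alpha_k)=-1$. So all the monomials \eqref{eq:small} have modulus less than $1$, provided that \eqref{eq:rel} holds, that is,
\begin{equation}\label{eq:tau}
\sum_{b\in-}\tau_b\gamma_b=\sum_{b\in+}\tau_b\gamma_b.
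\end{equation}

\begin{example}[all types except $E_8$]
A Du Val singularity other than $E_8$ contains a smooth curve through the singular point. Blowing up this curve extracts one exceptional curve and leaves singularities with smaller Dynkin diagrams. Hence caps exist, and the $\gamma_f$ of a cap span $\fh$.

Blowing up a compact curve $\alpha$ adds $(\alpha,\alpha')$ to $Z\cdot\alpha'$. So there are blocks $W$, with arbitrarily many compact centers, on which $Z$ is nef. For such a block, Kawamata--Viehweg vanishing gives $H^1(W,\cO(Z))=0$. A general section of the globally generated bundle $\cO(2Z)|_Z$ therefore extends to $W$, and \eqref{eq:smoothing} applies with $m=1$.

Here $W_+=W$, and $W_-$ is a further blow-up of $W$. To solve \eqref{eq:tau}, use the same $\tau_b$ for the common centers and much smaller ones for the others, and then perturb the $\tau_f$ of one cap.
\end{example}

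\begin{example}[the 3-folds $Y_\kappa$]\label{ex:Y}
Let $G=u_1u_2$, and let $c_1,\dots,c_{\kappa+2}$ be distinct and nonzero. Let $W$ be the blow-up of $\bar W$ at the singular point of $\bar Z$, with exceptional plane $\{\mathsf z=0\}$. On $W$, equation \eqref{eq:Ykappa} becomes
\[
\eta\eta'=s\,\mathsf z^{\kappa-2}\,\mathsf f_1\cdots \mathsf f_{\kappa+2}.
\]
Here $\mathsf z$ cuts out the exceptional curve $\alpha\subset Z$, and each $\mathsf f_i$ cuts out two disjoint lines. Assign $\mathsf f_1$ to $W_-$. Assign the remaining $\mathsf f_i$, followed by the factors $\mathsf z$, to $W_+$.

Blowing up a point and then a line through it is the same as blowing up the line and then the fiber over the point. Hence $W_\pm$ are blocks. Together they have $\kappa$ compact centers and $2\kappa+4$ non-compact ones. We have $(\gamma_f,\alpha)=-1$ for the two centers in the caps, and $(\gamma_f,\alpha)=1$ for the others. The single equation \eqref{eq:tau} is solved by rescaling the $\tau_b$ of one block.
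\end{example}

\section{A-model Topological Strings}\label{sec:A}

\subsection{Relative invariants}
Consider a 3-fold projective over $U$, relative to an anticanonical divisor consisting of one or two copies of $Z$. Connected relative stable maps with $n$ ordered contact points have virtual dimension $n$. For $n\ge1$ the evaluation map to $Z^n$ is proper, so the virtual class defines a tensor in
\[
H^{BM}_{2n}(Z^n;\bC)=H^2(Z;\bC)^{\otimes n}.
\]
This tensor is deformation invariant. We weight it by $(-\ii\hbar)^{2g-2+n}$.

The degeneration formula \cite{Li} is an identity of cycles and is local over $U$. It is a sum over graphs whose vertices are connected relative moduli spaces, and an edge of contact order $m$ has weight $m$. Suppose that a connected graph has a vertex with compact moduli space, or a leg with a compactly supported insertion. Its contribution can then be computed by attaching vertices one at a time, always with compact supports. Since the intersection form identifies $H_2(Z;\bC)$ with $H^2(Z;\bC)$, the result is the contraction of the vertex tensors by this form.

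Let $W'$ be the blow-up of a block $W$ along a smooth curve $\Gamma\subset Z$. Deform $W$ to the normal cone of $Z$, and blow up the strict transform of $\Gamma\times\mathbb A^1$. This degenerates $(W',Z)$ to $W\cup M$, where $M$ is a $\bP^1$-bundle over $Z$ blown up along $\Gamma$ in one of its sections. We call $M$ a \emph{slab}.

Repeating this replaces $\cY_0$ by a chain. It begins with the cap $W^0_-$, has one slab for each center outside the caps, and ends with the cap $W^0_+$. Each slab is a conic bundle $\pi:M\to Z$ with two disjoint sections $Z^-$ and $Z^+$, labeled in the direction of the chain. The nodes of its singular fibers form a curve $\Gamma^\circ\cong\Gamma$.

For a compact center $k$, the curve $\Gamma^\circ$ has K\"ahler monomial $Q_k$. Its self-intersection in the component of $\pi^{-1}(\Gamma)$ meeting $Z^-$ is $d_k$. For $k\in-$ both statements are immediate from the construction. For $k\in+$ they follow from the symmetric statements together with \eqref{eq:ss} and \eqref{eq:rel}.

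\subsection{The slabs}

\begin{lemma}\label{lem:slab}
Let $M$ be a slab with center $\Gamma$.
\begin{enumerate}
\item In $m$ times the fiber class, the only nonzero connected tensor has genus $0$ and one contact on each side. It equals $\frac1m$ times the diagonal.
\item In all other classes the tensors are multiples of $\Gamma^{\otimes n}$. Record a contact of order $m$ on $Z^\mp$ by a variable $t_{\pm m}$. The exponential of the generating series of these multiples is
\begin{equation}\label{eq:slab}
\sum_\lambda w(\lambda)\exp\Big(\sum_{m\ne0}\frac{(-1)^{m-1}\ii}{m}\,e_\lambda(m\hbar)\,t_m\Big).
\end{equation}
If $\Gamma$ is non-compact, only $\lambda=\emptyset$ occurs, with $w=1$. If $\Gamma$ is the compact center $k$, then
\[
w(\lambda)=w_k(\lambda):=\prod_{\square\in\lambda}\frac{(-1)^{d_k}Q_k\,e^{(d_k+1)c(\square)\hbar}}{\vs(h(\square)\hbar)^2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
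The pullback of the symplectic form of $Z$ defines a cosection of the obstruction sheaf \cite{KL,MPT}. The map $\pi$ is a submersion away from $\Gamma^\circ$. The cosection is therefore surjective at any map having a component which is neither contracted by $\pi$ nor contained in $\Gamma^\circ$. So the virtual class vanishes unless $\pi_*\beta=0$, or $\Gamma$ is compact and $\pi_*\beta$ is a multiple of $\Gamma$.

Suppose that $\pi_*\beta=0$. The evaluation map then lands in the small diagonal of $Z^n$, so $n\le2$. If $\beta$ is a multiple of the fiber, there are contacts on both sides. Hence $n=2$, and the coefficient of the diagonal can be computed over the generic point of $Z$. There $M$ is a product. The genus $0$ cover contributes $1/m$, and higher genera vanish by Mumford's relation $\lambda_g^2=0$. This proves (1).

If $\pi_*\beta=0$ and $\beta$ is not a multiple of the fiber, the curve lies over a point of $\Gamma$. So $n=1$, and the tensor is a multiple of $\Gamma$. The multiple is computed at the generic point of $\Gamma$ and does not depend on whether $\Gamma$ is compact. It thus remains to prove (2) for compact $\Gamma$.

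In that case all the relevant maps lie over $\Gamma$, so the tensors are multiples of $[\Gamma^n]$. We may replace $Z$ by $T^*\bP^1$, which has the same formal neighborhood of $\Gamma$. Then $M$ is toric. Its graph has two vertices joined by the edge $\Gamma^\circ$, and each vertex has one leg on $Z^-$ and one on $Z^+$. By localization on $\Gamma^n$, the coefficient of $[\Gamma^n]$ is read off from the terms in which all contacts lie on the legs of the first vertex.

These terms are given by the topological vertex \cite{AKMV,LLLZ,MOOP}, which we use in the form of \cite{ORV}. Let $\lambda$ be the partition on $\Gamma^\circ$, and put $q=e^\hbar$ and $\rho=(-\frac12,-\frac32,\dots)$. The factors not involving the legs multiply to $w_k(\lambda)$; this is the weight of $\lambda$ in the formula of \cite{BP} for $\cO(d_k)\oplus\cO(-2-d_k)$. In the framing determined by $\pi$, the two legs contribute
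\[
\sum_\nu s_{\mu^-/\nu}(q^{\lambda+\rho})\,s_{\mu^+/\nu}(q^{\lambda^t+\rho}).
\]
In the basis of power sums this is the exponential of a bilinear term and a linear term. The bilinear term is the contribution (1). The linear term has coefficients
\[
p_m(q^{\lambda+\rho})=e_\lambda(m\hbar),\qquad p_m(q^{\lambda^t+\rho})=-e_\lambda(-m\hbar),
\]
each multiplied by the usual one-leg normalization $(-1)^{m-1}\ii/m$. This gives \eqref{eq:slab}.
\end{proof}

\subsection{The caps}
Let $W^0$ be a cap. Let $\epsilon$ be the class of a general fiber of $W^0\to U$, and let $\epsilon_f$ be the class of a general fiber of the exceptional divisor of $f$.

\begin{lemma}\label{lem:cap}
The nonzero connected tensors of $(W^0,Z)$ with $n\ge1$ are the following.
\begin{enumerate}
\item In class $m\epsilon$ and genus $0$, with contacts $(m,m)$: $-\frac1m$ times the diagonal.
\item In the classes $m\epsilon_f$ and $m(\epsilon-\epsilon_f)$, with one contact of order $m$, summed over the genus: respectively
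\[
\frac{(-1)^{m-1}\ii}{m\,\vs(m\hbar)}\,\Gamma_f\qquad\text{and}\qquad-\frac{(-1)^{m-1}\ii}{m\,\vs(m\hbar)}\,\Gamma_f.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We first deform the pair. Start from $\bar Z_t=\{\xi^2=G+t\}\subset\bar W$, and extend the centers over the $t$-disk one at a time.

At each step the strict transforms form a family of Du Val surfaces. After a finite base change this family has a simultaneous resolution with central fiber $Z$ \cite[Theorem 4.28]{KM}. The strict transform in $Z$ of the next center has no compact component. Its line bundle is therefore nef and has no $H^1$, so the curve extends to a divisor on the simultaneous resolution. This divisor embeds in the ambient family, because it does so at $t=0$. We blow it up and continue.

We obtain a deformation $(W_t,Z_t)$ of $(W^0,Z)$ in which $Z_t=\bar Z_t$ is a finite double cover of $U$ for $t\ne0$. The equations of the extended centers may be changed by arbitrary multiples of $t$. So we may assume that, for $t\neq0$, the centers map birationally onto curves in $U$ which have no component in common with each other or with the branch curve.

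Let $\sigma$ be the covering involution of $Z_t$. Since $Z_t/\sigma=U$ is contractible, $\sigma$ acts by $-1$ on $H^2(Z_t;\bC)$.

A connected curve in $W_t$ lies over one point of $U$. So the image of the evaluation map is finite over $U$, and the tensor vanishes for $n>2$.

If $n=2$, the tensor is determined over the generic point of $U$. There the fiber is $\bP^1$ relative to two points exchanged by $\sigma$. As in Lemma \ref{lem:slab}(1), we get $\frac1m$ times the graph of $\sigma$. This is (1).

If $n=1$, the generic fiber does not contribute, so the tensor is supported over the branch curve and the images of the centers. A curve in $Z_t$ over the branch curve is fixed by $\sigma$, and so its class is zero. Over a general point of the image of the center $f$, the fiber has two components, of classes $\epsilon_f$ and $\epsilon-\epsilon_f$. They meet $Z_t$ on $\Gamma_f$ and $\sigma\Gamma_f$ respectively. Near this fiber the pair is isomorphic to a slab, so Lemma \ref{lem:slab}(2) gives (2).
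\end{proof}

\subsection{The A-model partition sum}
Let $\bl=(\lambda_k)$ be a tuple of partitions indexed by the compact centers, and put $\lambda_f=\emptyset$ for the others. Write $\cE_b(m)=X_b^m\,e_{\lambda_b}(m\hbar)$ and
\begin{multline}\label{eq:H}
H(\bl)=-\sum_{a,b}(\gamma_a,\gamma_b)\sum_{m\ge1}\frac1m\Big[\Big(\delta_{a<b}+\frac{p^m}{1-p^m}\Big)\cE_a(-m)\cE_b(m)\\
+\frac{\cE_a(m)\cE_b(m)+p^m\cE_a(-m)\cE_b(-m)}{2(1-p^m)}\Big].
\end{multline}
The outer sum is over ordered pairs of centers of which at least one is compact. Define
\[
\sw(\bl)=e^{H(\bl)}\prod_kw_k(\lambda_k),\qquad\cZ=\sum_\bl\sw(\bl).
\]

\begin{theorem}\label{thm:A}
The sum of the charged terms of $\log\cZ$ is $\sum_{g\ge0}(-\hbar^2)^{g-1}F_g^Y$.
\end{theorem}

\begin{proof}
Apply the degeneration formula to $\cY$, and then to $W_\pm$. By Lemmas \ref{lem:slab} and \ref{lem:cap}, a connected graph with charged class and nonzero contribution has a vertex of the kind in Lemma \ref{lem:slab}(2) at a compact center. That vertex has compact moduli space, so the graph is evaluated by contracting tensors.

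The two-valent vertices in part (1) of the two lemmas join into strands. A strand passes through a slab unchanged, and it is reflected with a sign $-1$ at a cap. Lemma \ref{lem:cap}(2) says that a center $f$ in a cap contributes exactly as if it had its own slab: the second tensor there is the leg facing the cap, followed by a reflection.

The terms of \eqref{eq:slab} are exponentials of linear forms. By Wick's theorem, for fixed $\bl$ the sum over all systems of strands is the exponential of the sum over single strands.

A strand of order $m$ which leaves $a$ to the right and reaches $b$ from the left has weight
\[
\frac{\Gamma_a\cdot\Gamma_b}m\,e_{\lambda_a}(-m\hbar)\,e_{\lambda_b}(m\hbar)\,(p^\nu X_b/X_a)^m.
\]
Here $\nu$ is the number of round trips, with $\nu\ge0$ if $a<b$ and $\nu\ge1$ otherwise. A strand joining two left legs has weight
\[
\frac{\Gamma_a\cdot\Gamma_b}m\,e_{\lambda_a}(m\hbar)\,e_{\lambda_b}(m\hbar)\,(p^\nu X_aX_b)^m,\qquad\nu\ge0,
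\]
since $\ii^2$ cancels the sign of the reflection. For two right legs, replace $\hbar$ by $-\hbar$ and the monomial by $(p^\nu/X_aX_b)^m$ with $\nu\ge1$. Strands of the last two kinds are unordered. Since $\Gamma_a\cdot\Gamma_b=-(\gamma_a,\gamma_b)$, the total is \eqref{eq:H}.

We have omitted closed strands and strands joining two non-compact centers. Each of these is a whole connected graph, and its class is uncharged.
\end{proof}

\section{Geometry of the Mirror Curve}\label{sec:curve}

\subsection{Notation}
Let $E=\bC/(2\pi\ii\bZ+\bZ\log p)$, with Weierstrass function $\wp$. Put
\begin{gather*}
\vartheta(x)=\vs(x)\prod_{\nu\ge1}(1-p^\nu e^x)(1-p^\nu e^{-x}),\qquad L(x,x')=\log\frac{\vartheta(x'-x)}{\vartheta(x'+x)},\\
\sfb(x,x')=-\partial_x^2L=-\partial_{x'}^2L=\wp(x-x')-\wp(x+x').
\end{gather*}
Thus $\sfb\,dx\,dx'$ is the Bergman kernel of $E/\pm1\cong\bP^1$. For $v\in\fh$ we write $v^k=\frac12(\alpha_k,v)$. Define
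\[
y_\cl(x)=\sum_b\gamma_b\,L(x,x_b).
\]

Let $D_k$ be the disk $|x-x_k|\le1$, with coordinate $u=x-x_k$. On $\cU_\delta$ with $\delta$ small, the disks $\pm D_k$ are disjoint in $E$ and contain none of the points $\pm x_f$. For $x$ near $x_k$ and $x'$ near $x_b$ put
\begin{multline*}
\ell_{kb}(x,x')=\sum_{m\ge1}\frac1m\Big[\frac{e^{m(x+x')}+p^me^{-m(x+x')}}{1-p^m}\\
-\Big(\delta_{k<b}+\frac{p^m}{1-p^m}\Big)e^{m(x'-x)}-\Big(\delta_{b<k}+\frac{p^m}{1-p^m}\Big)e^{m(x-x')}\Big].
\end{multline*}
Expanding the product for $\vartheta$ gives, modulo $2\pi\ii$,
\begin{equation}\label{eq:ell}
\ell_{kb}=\begin{cases}L-x,&b>k,\\ L-x'+\pi\ii,&b<k,\\ L-\frac12(x+x')-\log\vs(x-x'),&b=k.\end{cases}
\end{equation}
Together with \eqref{eq:ss} and \eqref{eq:Qk}, this yields on $D_k$
\begin{equation}\label{eq:Rcl}
e^{2y_\cl^k}=\frac{(-1)^{d_k}Q_k\,e^{(d_k+1)u}}{\vs(u)^2}\exp\Big(\sum_b(\alpha_k,\gamma_b)\,\ell_{kb}(x,x_b)\Big)=:\frac{Q_k\,a_k(x)}{u^2}.
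\end{equation}
The functions $a_k^{\pm1}$ are holomorphic on $D_k$ and bounded uniformly on $\cU_\delta$.

Let $\cH$ be the space of odd holomorphic $\fh$-valued functions $\psi$ on $E\setminus\bigcup\pm D_k$ with the following property. On $\partial D_k$, $\psi$ has an absolutely convergent Laurent series whose negative part is $\alpha_ks_k$, where $s_k=O(u^{-2})$. Any such $s_k$ are realized by Cauchy integrals against a primitive of $\sfb$. An odd holomorphic function on $E$ vanishes. Hence $\psi\mapsto(s_k)$ is an isomorphism of Banach spaces, with bounds uniform on $\cU_\delta$.

\subsection{The mirror curve}
We include auxiliary parameters $\zeta_k$ with $|\zeta_k|<2$. The mirror of $Y$ is the case $\zeta_k=1$.

\begin{proposition}\label{prop:curve}
If $\delta$ is small, then at each point of $\cU_\delta$ there is a unique small $\psi\in\cH$ such that $y=y_\cl+\psi$ satisfies, for all $k$,
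\begin{equation}\label{eq:RH}
e^{-y^k}+\zeta_ke^{y^k}\ \text{ extends holomorphically to }D_k.
\end{equation}
It is holomorphic in all the parameters, and the linearization of \eqref{eq:RH} at $\psi$ is invertible.
\end{proposition}

\begin{proof}
By \eqref{eq:Rcl}, condition \eqref{eq:RH} says that
\begin{equation}\label{eq:Pk}
u\,e^{-\psi^k}+\zeta_kQ_ka_k\,u^{-1}e^{\psi^k}
\end{equation}
has zero negative part on $\partial D_k$. Regard $\zeta_kQ_k$ as an independent variable. When these variables vanish, $\psi=0$ is a solution. The linearization there is $\psi\mapsto(-us_k)_k$, which is an isomorphism onto the space of all negative parts. The holomorphic implicit function theorem applies, with bounds uniform on $\cU_\delta$.
\end{proof}

Suppose that all $\zeta_k\neq0$, and put $\phi_k=y^k+\frac12\log\zeta_k$. The function \eqref{eq:Pk} is close to $u$ and equals $2\sqrt{\zeta_kQ_ka_k}\cosh\phi_k$. The set where $\cosh\phi_k\in[-1,1]$ is therefore a small arc $I_k$, which lies in $|u|<\frac12$. Solving for $\phi_k$ extends $y$, as a multivalued function, to the complement of the arcs.

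Let $A_k$ be the double cover of $D_k$ branched at the two ends of $I_k$. It is an annulus with coordinate $e^{\phi_k}$, and its involution $z\mapsto\bar z$ inverts this coordinate. The components of $y$ orthogonal to $\alpha_k$ are holomorphic on $D_k$. So continuation across $I_k$ acts on $dy$ as the reflection in $\alpha_k$.

\begin{definition}
Cut $E/\pm1$ along the arcs $I_k$, and take one copy for each element of the Weyl group. The \emph{mirror curve} $\Sigma$ is the compact curve obtained by gluing these copies along each $I_k$ according to the reflection in $\alpha_k$. The copy labeled by the identity is the \emph{principal sheet}.
\end{definition}

The condition $s_k=O(u^{-2})$ is the mirror map. It expresses the K\"ahler parameters as $A$-periods:
\[
x_k=-\frac1{2\pi\ii}\oint_{\partial D_k}x\,dy^k.
\]

\begin{example}[Example \ref{ex:Y}, continued]\label{ex:curve}
For $Y_\kappa$ put $m_f=(\gamma_f,\alpha)x_f$, so that \eqref{eq:rel} reads $\sum_fm_f=2\sum_kx_k$. Take $\zeta_k=1$ and set
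\[
T(x)=\prod_f\vartheta(m_f-x),\qquad\mathsf y(x)=T(-x)\,e^{-(\alpha,\psi)/2}\prod_k\frac{\vartheta(x_k-x)}{\vartheta(x_k+x)}.
\]
Then $\mathsf y(x)\mathsf y(-x)=T(x)T(-x)$ and $e^{(\alpha,y)}=\mathsf y(-x)/\mathsf y(x)$. By \eqref{eq:RH}, the function $P(x)=\mathsf y(x)+\mathsf y(-x)$ is entire. It is thus an even theta function of degree $2\kappa+4$, and we obtain \eqref{eq:vD}.

At the four half-periods $e^{(\alpha,y)}=1$, so $P(x)^2=4T(x)T(-x)$ there. These four conditions leave $\kappa-1$ parameters in $P$. The curve $\Sigma$ is a double cover of $\bP^1$ with $2\kappa$ branch points, so its genus is $\kappa-1$. Curves of this form were proposed for the E-string and for minimal $D$-type conformal matter in \cite{HKYY,CHKSW,CLW}.
\end{example}

\section{B-model Topological Strings}\label{sec:B}

\subsection{The recursion}
We work with Weyl equivariant $\fh$-valued differentials on $\Sigma$, and describe them on the principal sheet. If $\omega$ is such a differential, then $\omega^k$ is a differential on $A_k$ which is odd under $z\mapsto\bar z$.

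The loops around the arcs on all the sheets span an invariant Lagrangian subspace of $H_1(\Sigma)$. Take the Bergman kernel of $\Sigma$ normalized on these loops, and sum its translates against the reflection representation. The result is a symmetric equivariant $\fh\otimes\fh$-valued bidifferential $B$. It has zero periods around the arcs, and $B-\mathsf C\,\sfb\,dx\,dx'$ is holomorphic on the principal sheet. Here $\mathsf C\in\fh\otimes\fh$ is dual to the form $(\ ,\ )$.

Put $\omega_{0,1}=y\,dx$ and $\omega_{0,2}=B$. For $2g-2+n>0$ and $K=\{2,\dots,n\}$, define
\begin{multline}\label{eq:TR}
\omega_{g,n}(z_1,z_K)=\sum_k\sum_{\fp\in\partial I_k}\Res_{z\to\fp}\frac{\int_{\bar z}^zB^k(\cdot,z_1)}{4\,(y^k(z)-y^k(\fp))\,dx(z)}\\
\cdot\Big(\omega^{kk}_{g-1,n+1}(z,\bar z,z_K)+{\sum}'\,\omega^k_{g_1,1+|K_1|}(z,z_{K_1})\,\omega^k_{g_2,1+|K_2|}(\bar z,z_{K_2})\Big)\\
+\delta_{n,1}\sum_f\Res_{x\to x_f}\Big(\gamma_f,\int^xB(\cdot,z_1)\Big)\,[\hbar^{2g}]\,\cS^{-1}\log(x-x_f)\,dx.
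\end{multline}
Superscripts refer to the first arguments. The primed sum is over $g_1+g_2=g$ and $K_1\sqcup K_2=K$, omitting the terms containing $\omega_{0,1}$. The term $\omega_{0,2}^{kk}(z,\bar z)$ means the value of $B^{kk}+\frac12\sfb\,dx\,dx'$ at $(z,\bar z)$, which is finite.

\begin{remark}
In type $A_r$, an equivariant differential is a differential of trace zero on an $(r+1)$-sheeted quotient of $\Sigma$. The first two lines of \eqref{eq:TR} are the Eynard--Orantin recursion on that curve. When the $\gamma_f$ are minuscule, as they are for $Y_\kappa$, the last line is the trace-free part of the logarithmic term of \cite{ABDKS2}.
\end{remark}

\subsection{Loop equations}
On the principal sheet write
\[
\omega_{g,n}=\big(\check W_{g,n}+\delta_{g,0}\delta_{n,2}\,\mathsf C\,\sfb\big)\,dx_1\cdots dx_n.
\]
From here on, $x_1,\dots,x_n$ with numerical subscripts are arguments of correlators. Fix $x_2,\dots,x_n$ outside the disks. The differential $\omega_{g,n}$ is equivariant, has the poles prescribed by \eqref{eq:TR}, and has zero periods around the arcs when $(g,n)\neq(0,1)$. So, as a function of $x_1$,
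\begin{equation}\label{eq:inH}
\check W_{g,n}-\delta_{n,1}[\hbar^{2g}]\,\cS^{-1}y_\cl\ \in\ \cH\otimes\fh^{\otimes(n-1)}.
\end{equation}

To state the loop equations, let $J(x)$ be a formal $\fh$-valued random function whose $n$-th cumulant is $\sum_g\hbar^{2g-2+2n}\check W_{g,n}$. For formal variables $v_2,\dots,v_n\in\fh$ put
\[
\Lambda=\hbar^{-2}\sum_{i\geq2}(v_i,J(x_i)),\qquad\chi(x)=\sum_{i\geq2}\sfb(x,x_i)\,v_i,\qquad\langle\,\cdot\,\rangle_\Lambda=\frac{\langle e^\Lambda\,\cdot\,\rangle}{\langle e^\Lambda\rangle}.
\]

\begin{lemma}\label{lem:Bloop}
\begin{enumerate}
\item At each $\fp\in\partial I_k$, the series $\langle(J^k+\chi^k-y^k(\fp))^2\rangle_\Lambda$ is holomorphic.
\item The following series extends holomorphically from $\partial D_k$ to $D_k$:
\begin{equation}\label{eq:loop}
\big\langle e^{-\cS(J^k+\chi^k)}+\zeta_k\,e^{\cS(J^k+\chi^k)}\big\rangle_\Lambda.
\end{equation}
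\end{enumerate}
\end{lemma}

\begin{proof}
Consider the local spectral curve $\bigsqcup A_k$ with the functions $x$ and $\phi_k$ and the bidifferential $B^{kl}+\frac12\delta_{kl}\,\sfb\,dx\,dx'$. Near the ramification points, \eqref{eq:TR} is the odd part of the usual recursion on this curve, with a holomorphic term added to each $\omega_{g,1}$. Its solution is symmetric and satisfies the linear and quadratic loop equations \cite{BEO,BS,ABDKS2}. The quadratic loop equation is (1).

By \cite[Proposition 5.5]{ABDKS1}, these two equations imply all the higher loop equations. This is a local statement: for each power of $t$, the correlators of the normally ordered field $\exp\big(\vs(t\hbar\partial_x)(\hbar\partial_x)^{-1}J\big)$, summed over the two sheets, have no pole at the ramification point. On each sheet, each coefficient of $\hbar$ is $e^{t\phi_k}$ times a polynomial in $t$. We may therefore put $t=1$.

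The even part of the bidifferential contributes only a common invertible holomorphic factor. Since $\phi_k(\fp)\in\pi\ii\bZ$, what remains of the sum over the two sheets is $\zeta_k^{-1/2}$ times \eqref{eq:loop}. So \eqref{eq:loop} is holomorphic on $A_k$ and invariant under $z\mapsto\bar z$. This proves (2).
\end{proof}

\subsection{$B$-cycles and free energies}
Let $\zeta_j=1$ for all $j$, and suppose that $\alpha_k=\alpha_l$. Choose a path on the principal sheet from an end $\fp_l$ of $I_l$ to an end $\fp_k$ of $I_k$, together with a branch of $y^k=y^l$ which vanishes at both ends. This is possible because $e^{y^k}=1$ at one end of each arc, and winding around the arc changes $y^k$ by $2\pi\ii$.

Let $B_{kl}$ be the cycle which follows this path and returns on the reflected sheet, making small detours around $\fp_k$ and $\fp_l$. Put $\oint_{B_{kl}}\omega=\oint_{B_{kl}}\omega^k$. In type $A$ this is the ordinary period on the $(r+1)$-sheeted curve. For $\omega=\omega_{g,1}$ with $g\ge1$, it does not depend on the choices made.

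The special geometry relations $\partial_{kl}\check F_g=\oint_{B_{kl}}\omega_{g,1}$ of \cite{EO07} define the B-model free energies $\check F_g$ up to functions of $p$ and the $x_f$.

\section{All Genus Mirror Symmetry}\label{sec:proof}

\subsection{The A-model weights}
For $\square\in\lambda_k$ put $x_\square=x_k+c(\square)\hbar$. Put $L_{kb}=L$ for $b\ne k$, and $L_{kk}(x,x')=L(x,x')-\log(x-x')$.

\begin{lemma}\label{lem:weight}
The ratio $\sw(\bl)/\sw(\emptyset)$ equals
\[
\prod_k\prod_{\square\in\lambda_k}\frac1{(h(\square)\hbar)^2}\exp\sum_b(\alpha_k,\gamma_b)\Big(L_{kb}(x_\square,x_b)+\frac12\sum_{\square'\in\lambda_b}\vs(\hbar\partial_x)^2L_{kb}(x_\square,x_{\square'})\Big).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:e}, a box of $\lambda_k$ adds $\vs(m\hbar)e^{mx_\square}$ to $\cE_k(m)$. Substituting this in \eqref{eq:H} shows that $H(\bl)-H(\emptyset)$ is the exponent in the statement, with $\ell_{kb}$ in place of $L_{kb}$.

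Now multiply by $\prod_kw_k(\lambda_k)$ and use \eqref{eq:ell}. As in \eqref{eq:Rcl}, the affine terms cancel the numerators of the $w_k$. We obtain the stated formula, except that $\vs(h\hbar)$ appears in place of $h\hbar$, and $\log\vs(x-x')$ in place of $\log(x-x')$.

These two differences cancel. Indeed, for every even function $\mathsf g$,
\[
\sum_\square \mathsf g(h)=\sum_\square \mathsf g(c)+\frac12\sum_{\square,\square'}\big(\mathsf g(c-c'+1)+\mathsf g(c-c'-1)-2\mathsf g(c-c')\big).
\]
This is the equality of the two standard formulas for the tangent character of $\mathrm{Hilb}(\bC^2)$ at $\lambda$. Apply it to $\mathsf g(c)=\log(\vs(c\hbar)/c\hbar)$.
\end{proof}

\subsection{The A-model correlators}
From now on $J$ denotes the function
\[
J(x)=\sum_b\gamma_b\Big(\cS^{-1}L(x,x_b)+\hbar^2\sum_{\square\in\lambda_b}\cS\,\partial_x^2L(x,x_\square)\Big).
\]
The brackets $\langle\,\cdot\,\rangle$ denote the normalized average with weights $\sw(\bl)\prod_k\zeta_k^{|\lambda_k|}$, as a formal power series in $\zeta$. On $D_k$ we have
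\begin{equation}\label{eq:split}
J^k=\rho_k-\cS^{-1}\log(x-x_k)-\hbar^2\sum_{\square\in\lambda_k}\cS\,\partial_x^2\log(x-x_\square),
\end{equation}
where $\rho_k=\rho_k(x;\bl)$ is holomorphic. It is obtained from $J^k$ by replacing $L$ with $L_{kb}$.

\begin{lemma}\label{lem:Aloop}
The $n$-th cumulant of $J$ has the form $\sum_{g\geq0}\hbar^{2g-2+2n}W_{g,n}$. The $W_{g,n}$ satisfy \eqref{eq:inH} and Lemma \ref{lem:Bloop}(2), to each order in $\zeta$.
\end{lemma}

\begin{proof}
Insert $\exp\big(\hbar^{-1}\sum_{k,m}t_{k,m}\,e_{\lambda_k}(m\hbar)\big)$ into $\cZ$. By Lemma \ref{lem:slab}, this adds free legs to the graphs in the proof of Theorem \ref{thm:A}. A connected graph of total genus $g$ still has weight proportional to $\hbar^{2g-2}$. So the $n$-th joint cumulants of the quantities $\hbar\,e_{\lambda_k}(m\hbar)$ are even in $\hbar$ and of order $\hbar^{2n-2}$.

By \eqref{eq:e}, the same holds for the quantities $\hbar^2\sum_{\square\in\lambda_k}(\cS v)(x_\square)$ with $v=e^{m(x-x_k)}$ and $m\in\bZ\setminus0$. At each order in $\zeta$ and $\hbar$ these cumulants are polynomials in the integers $m$. Hence the statement holds for all holomorphic $v$. Taking $v=\sfb(x,\cdot)$ gives the first claim. Property \eqref{eq:inH} is clear from the formula for $J$.

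For the loop equation, \eqref{eq:split} gives $e^{\cS J^k}=e^{\cS\rho_k}/\mathsf Y_{\lambda_k}$, where
\[
\mathsf Y_\lambda(x)=(x-x_k)\prod_{\square\in\lambda}\frac{(x-x_\square)^2-\hbar^2}{(x-x_\square)^2}=\frac{\prod_{\square\ \mathrm{addable}}(x-x_\square)}{\prod_{\square\ \mathrm{removable}}(x-x_\square)}.
\]
At a fixed order in $\zeta$ we may take $\hbar$ to be a small nonzero number.

Let $\bl'$ be obtained from $\bl$ by adding a box $\square$ to $\lambda_k$. Let $\varpi$ be the product of the hook lengths of $\lambda_k$, divided by that of $\lambda_k'$. By Kerov's formula \cite{Ke}, the residue of $1/\mathsf Y_{\lambda_k}$ at $x_\square$ is $\varpi$. The residue of $\mathsf Y_{\lambda_k'}$ at $x_\square$ is therefore $-\hbar^2/\varpi$. Lemma \ref{lem:weight} gives
\[
\frac{\sw(\bl')}{\sw(\bl)}=\frac{\varpi^2}{\hbar^2}\exp\big(\cS\rho_k(x_\square;\bl)+\cS\rho_k(x_\square;\bl')\big).
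\]
Adding the box also increases $\Lambda$ by $2\cS\chi^k(x_\square)$.

It follows that the residue at $x_\square$ of the second term of \eqref{eq:loop} for $\bl$ cancels that of the first term for $\bl'$. All poles in $D_k$ are simple and are paired in this way.
\end{proof}

\subsection{Identification of the correlators}

\begin{theorem}\label{thm:corr}
For all $g\ge0$ and $n\ge1$, the series $W_{g,n}$ converges for $|\zeta_k|<2$ when its arguments lie outside the disks of radius $\frac12$ around the points $\pm x_k$. Its sum is $\check W_{g,n}$.
\end{theorem}

\begin{proof}
At order $\hbar^0$, and with all $v_i=0$, the loop equation is \eqref{eq:RH}. The linearization of \eqref{eq:RH} at $\zeta=0$ is invertible, so it has only one formal solution beginning with $y_\cl$. Hence $W_{0,1}$ is the Taylor series of $y$.

We continue by induction on $2g-2+n$. By the cumulant expansion, the coefficient of $\hbar^{2g}v_2\cdots v_n$ in \eqref{eq:loop} is
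\[
\big(\zeta_ke^{y^k}-e^{-y^k}\big)W_{g,n}^k(x,x_2,\dots,x_n)+e^{-y^k}R_-+\zeta_ke^{y^k}R_+.
\]
Here $R_\pm$ are polynomials in derivatives of $\sfb$ and of correlators with smaller $2g-2+n$. Together with \eqref{eq:inH}, the vanishing of the negative parts of these expressions is an inhomogeneous linear equation in $\cH$. Its operator is the linearization in Proposition \ref{prop:curve}, which is holomorphic and invertible on the polydisk $|\zeta_k|<2$.

By Lemma \ref{lem:Bloop}, $\check W_{g,n}$ solves this equation wherever all $\zeta_k\ne0$. By induction, the inhomogeneous term is holomorphic on the whole polydisk, so $\check W_{g,n}$ extends there. By Lemma \ref{lem:Aloop}, $W_{g,n}$ is a formal solution of the same equation. It is therefore the Taylor series of $\check W_{g,n}$.

This proves the theorem for arguments outside the disks $\pm D_k$. The Laurent coefficients of $\check W_{g,n}$ in $\zeta$ are holomorphic outside the smaller disks, so the identity theorem gives the full statement.
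\end{proof}

\subsection{Remodeling: the free energies}

\begin{theorem}\label{thm:main}
Let $Y$ be of conic type. There is a $\delta>0$ such that, for all $g$ and all $k,l$ with $\alpha_k=\alpha_l$, the series $\partial_{kl}F_g^Y$ converges on $\cU_\delta$. For $g\ge2$,
\[
(-1)^{g-1}\,\partial_{kl}F_g^Y=\oint_{B_{kl}}\omega_{g,1}.
\]
For $g=0,1$ the two sides differ by a polynomial of degree at most $2-2g$ in the $x_b$ and $\log p$.
\end{theorem}

\begin{proof}
We write $\equiv$ for equality up to a term $P_0+\hbar^2P_1$ independent of $\bl$, where $P_g$ is a polynomial as in the statement.

Let $o_l\in\partial D_l$ and $o_k\in\partial D_k$ be the points where the path defining $B_{kl}$ crosses the two circles. Put $\varphi=J^k=J^l$, with the branch chosen along that path, and let $\Phi$ be a primitive of $\varphi$. Using \eqref{eq:split}, near $\partial D_k$ write
\[
\Phi=\Phi_k-(u\log u-u)+O(u^{-1}),\qquad\Phi_k'=\rho_k.
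\]
Define
\[
\cP_k=2(\cS^{-1}\Phi_k)(x_k)+2\hbar^2\sum_{\square\in\lambda_k}(\cS\rho_k')(x_\square),
\]
and define $\cP_l$ in the same way. The difference $\cP_k-\cP_l$ does not depend on the choice of $\Phi$.

\smallskip
\emph{Step 1: $\hbar^2\partial_{kl}\log\sw(\bl)\equiv\cP_k-\cP_l$.}
Differentiate the formula of Lemma \ref{lem:weight} in $x_k$. Moving the boxes of $\lambda_k$ gives the second term of $\cP_k$. The remaining dependence on $x_k$ gives
\[
\hbar^2\sum_j\sum_{\square\in\lambda_j}(\alpha_j,\gamma_k)\,\partial_{x'}L_{jk}(x_\square,x')\big|_{x'=x_k}.
\]
Since $\vartheta$ is odd, $\partial_xL(x,x')=\partial_xL(x',x)$. So this expression is the contribution of the boxes to $2(\cS^{-1}\Phi_k)(x_k)$, when $\partial_xL$ is used as the primitive of $\partial_x^2L$.

It remains to treat $\bl=\emptyset$. Differentiating \eqref{eq:H} gives
\[
\hbar^2\partial_{x_k}H(\emptyset)=\sum_b(\alpha_k,\gamma_b)\,(\cS^{-2}\partial_x^{-1}\ell_{kb})(x_k,x_b),
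\]
where $\partial_x^{-1}e^{mx}=e^{mx}/m$. On the other hand, for $\bl=\emptyset$ the function $2\cS^{-1}\Phi$ is a primitive of $\sum_b(\alpha_k,\gamma_b)\,\cS^{-2}L(x,x_b)$ along the path.

For $b\ne k$, compare the $b$-th term of this primitive near $x_k$ with $\cS^{-2}\partial_x^{-1}\ell_{kb}$. By \eqref{eq:ell} and the inversion formula for the dilogarithm, they differ by $\cS^{-2}$ applied to a quadratic polynomial. For $b=k$, the regular part $\Phi_k$ also contains a primitive of the even function $\log(\vs(u)/u)$. The derivatives of this primitive of positive even order vanish at $u=0$. Hence $\cP_k\equiv\hbar^2\partial_{x_k}H(\emptyset)$, up to a constant of integration which is the same for $k$ and $l$. This completes Step 1.

\smallskip
\emph{Step 2: for every $\bl$, with the integral starting at $o_k$,}
\begin{equation}\label{eq:step2}
\frac1{2\pi\ii}\oint_{\partial D_k}\varphi^2\,dx=\cP_k-2\Phi(o_k)+2\pi\ii\,u_0,\qquad u_0=o_k-x_k.
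\end{equation}
Write \eqref{eq:split} as $\varphi=\rho_k-\log u-s$, where $s=O(u^{-2})$. Let $\tilde s=O(u^{-1})$ be the primitive of $s$. Then
\begin{align*}
\tfrac1{2\pi\ii}\textstyle\oint(\rho_k-s)^2\,dx&=-2\Res\rho_ks,\\
\tfrac1{2\pi\ii}\textstyle\oint(\rho_k-s)\log u\,dx&=(\Phi_k-\tilde s)(o_k)-\Phi_k(x_k),\\
\tfrac1{2\pi\ii}\textstyle\oint\log^2u\,dx&=2u_0\log u_0-2u_0+2\pi\ii\,u_0.
\end{align*}
For even $\nu\ge2$ we have $-\Res\,\rho_k\,\partial_x^\nu\log(x-x')=\Phi_k^{(\nu)}(x')$. Therefore $2\Phi_k(x_k)-2\Res\rho_ks=\cP_k$, and \eqref{eq:step2} follows.

\smallskip
\emph{Step 3: the period.}
Take expectations in \eqref{eq:step2}. By Theorem \ref{thm:corr} we may put $\zeta_j=1$ and use the B-model correlators, which continue to the annulus $A_k$. Let $c_k$ be the part of $B_{kl}$ in $A_k$; it runs from $o_k$ to $\bar o_k$. Cut $A_k$ along $c_k$, so that $y^k$ becomes single-valued.

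The form $\langle\varphi^2\rangle\,dx$ has no residues. Indeed, at a ramification point $\fp$ the function $\langle(\varphi-y^k(\fp))^2\rangle$ is holomorphic by Lemma \ref{lem:Bloop}(1), and the odd forms $\omega^k_{g,1}$ have no residue there.

Its integral over the boundary of the cut annulus therefore vanishes. The first boundary circle is $\partial D_k$. On the second one $\varphi$ is replaced by $-(\varphi+2\pi\ii)$. Across the cut, $\varphi$ jumps by $-2\pi\ii$. Since $\oint\varphi\,dx=-2\pi\ii\,u_0$ and $\int_{c_k}dx=0$, we get
\[
2\oint_{\partial D_k}\langle\varphi^2\rangle\,dx-2(2\pi\ii)^2u_0-4\pi\ii\int_{c_k}\langle\varphi\rangle\,dx=0.
\]
Comparison with \eqref{eq:step2} gives $\langle\cP_k\rangle=2\langle\Phi(o_k)\rangle+\int_{c_k}\langle\varphi\rangle\,dx$. The same holds for $l$. By Step 1,
\[
\hbar^2\partial_{kl}\log\cZ\equiv\Big(2\int_{o_l}^{o_k}+\int_{c_k}-\int_{c_l}\Big)\langle\varphi\rangle\,dx=\sum_{g\ge0}\hbar^{2g}\oint_{B_{kl}}\omega_{g,1}.
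\]

The vector field $\partial_{kl}$ annihilates the uncharged terms. By Theorem \ref{thm:A}, the left side is $\sum_g(-1)^{g-1}\hbar^{2g}\partial_{kl}F_g^Y$. The convergence in $\zeta$ is locally uniform on $\cU_\delta$, so each $\partial_{kl}F_g^Y$ is the Laurent expansion of a holomorphic function on this Reinhardt domain. The constant $\delta$ was fixed in Section \ref{sec:curve} and does not depend on $g$.
\end{proof}

\subsection{The local rational elliptic surface}
The fiber of $Y_2$ over $0\in U$ consists of a del Pezzo surface $D$ of degree $2$ and two disjoint $(-1,-1)$-curves. The surface is the double cover of the exceptional plane in Example \ref{ex:Y}. The two curves lie over the strict transform of $\bP^1\times0$, and they meet $D$ in two conjugate points.

Flopping both curves blows up $D$ at these points. They are the base points of an anticanonical pencil, so the result is a rational elliptic surface $S$. Its exceptional curves $\epsilon_1,\epsilon_2$ are sections. The flopped 3-fold $Y^+$ has central fiber $S$, with normal bundle $K_S$, and $H_2(Y_2)=H_2(Y^+)=H_2(S)$.

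Since $-K_S$ is nef, connected stable maps to $Y^+$ with $K_S\cdot\beta\ne0$ factor through $S$, and so do their deformations. The invariants of $Y^+$ in these classes are thus the local invariants
\[
N_{g,\beta}(S)=\int_{[\overline{\mathcal M}_g(S,\beta)]^{\mathrm{vir}}}e(R^1\pi_*\mathrm{ev}^*K_S).
\]
By deformation invariance they are the same for all rational elliptic surfaces.

\begin{corollary}\label{cor:E}
Let $\omega_{g,1}$ be defined on the curve \eqref{eq:vD} with $\kappa=2$, and let $k<l$ be the two compact centers. Then for $g\geq2$
\[
(-1)^{g-1}\sum_{K_S\cdot\beta\neq0}(K_S\cdot\beta)\,N_{g,\beta}(S)\,Q^\beta=\oint_{B_{kl}}\omega_{g,1}.
\]
For $g=0,1$ the same holds up to polynomial terms. On the left side, the polylogarithms contributed by the multiples of $\epsilon_1$ and $\epsilon_2$ are continued analytically to $|Q^{\epsilon_i}|>1$.
\end{corollary}

\begin{proof}
The divisor $D$ specializes to $E_k\cup E_l$. Hence $\partial_{kl}Q^\beta=(D\cdot\beta)Q^\beta=(K_S\cdot\beta)Q^\beta$.

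We use the flop formula of \cite{LR}, whose proof is local along the flopping curves. It says that $Y_2$ and $Y^+$ have equal invariants in classes which are not multiples of these curves, and that the remaining terms are related by the stated continuation. The corollary now follows from Theorem \ref{thm:main} and Example \ref{ex:curve}.
\end{proof}

\end{document}
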